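# Scholze's conjecture on q-connections: failure over ℤ[[q−1]] and a proof over ℤ[[√q−1]]

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scholze conjectured that the category of flat $q$-connections on a smooth $\mathbb Z$-algebra is canonically independent of coordinates. Chatzistamatiou proved this after inverting 2. We show that the conjecture is false over $\mathbb Z$, with or without tensor products, and that it becomes true over $\mathbb Z$ after adjoining $\sqrt q$.

## 1. Introduction

Put $h=q-1$, $\Lambda=\mathbb Z[[h]]$ and $[n]_q=(q^n-1)/h$. A *framing* of a smooth $\mathbb Z$-algebra $R$ is an étale map $\mathbb Z[T_1,\dots,T_r]\to R$. It determines automorphisms $\gamma_i\equiv\mathrm{id}\pmod h$ of $R[[h]]$ with $\gamma_i(T_j)=q^{\delta_{ij}}T_j$, and operators $\nabla_i=(\gamma_i-1)/(hT_i)$.

Let $\mathcal C(R,T)$ be the category of finite projective $R[[h]]$-modules with commuting $\Lambda$-linear operators $\nabla_i$ satisfying
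$$\nabla_i(am)=\nabla_i(a)m+\gamma_i(a)\nabla_i(m).$$
On such a module put $\gamma_i=1+hT_i\nabla_i$. The operators $\nabla_i\otimes1+\gamma_i\otimes\nabla_i$ make $\mathcal C(R,T)$ symmetric monoidal. Reduction modulo $h$ gives ordinary flat connections, which do not depend on $T$.

Scholze [S, Conjecture 7.5] conjectured that $\mathcal C(R,T)$ is canonically independent of $T$.

### Previous results

Over $\mathbb Q$ the statement follows by taking logarithms of the $\gamma_i$ (compare [S, Lemma 4.1]). Pridham [P, Proposition 1.25] showed that, when the framing is compatible with a $\lambda$-ring structure, the category depends only on that structure. After $p$-completion, quasi-nilpotent objects are described by crystals on the sites of Bhatt–Scholze [BS]; see [C, GLQ, MT].

The strongest global result I know is due to Chatzistamatiou [C]. He constructs $p$-adic equivalences for all $p$ and patches them **after inverting 2**. He observes that his 2-adic operators do not globalize in general. This leaves open whether another construction works over $\mathbb Z$.

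### New results

"Canonical" needs an interpretation. Throughout, we require functors to be linear over the coefficient ring and to reduce to the usual functors on connections. For tensor categories, this alone is impossible.

**Theorem 1.** There is no $\Lambda$-linear symmetric monoidal equivalence
$$\Phi:\mathcal C(\mathbb Z[x],x)\longrightarrow\mathcal C(\mathbb Z[x],x+1)$$
admitting a natural isomorphism of connections $\Phi(M)/h\cong M/h$.

Without tensor products, we take "canonical" to include transitivity and compatibility with étale base change. A *natural system* assigns to every étale map $f:R\to R'$ of framed algebras, not necessarily respecting the framings, a $\Lambda$-linear functor $f^\dagger:\mathcal C(R,T)\to\mathcal C(R',T')$ such that:

* **(a)** $f^\dagger(M)/h\cong f^*(M/h)$, naturally in $M$;
* **(b)** $(gf)^\dagger\cong g^\dagger f^\dagger$;
* **(c)** if $f(T)=T'$, then $f^\dagger$ is isomorphic to extension of scalars.

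No coherence between these isomorphisms is required. Taking $f=\mathrm{id}_R$ with two framings gives the change-of-coordinates equivalences.

**Theorem 2.** No natural system exists, even in relative dimension one.

Now put $q=v^2$ and $t=v-1$. Define $\mathcal C'(R,T)$ as above, with $R[[t]]$ in place of $R[[h]]$.

**Theorem 3.** For every ring map $f:R\to R'$ between framed smooth $\mathbb Z$-algebras there is a $\mathbb Z[[t]]$-linear symmetric monoidal functor $f^\dagger:\mathcal C'(R,T)\to\mathcal C'(R',T')$. These functors form a pseudofunctor, reduce modulo $t$ to pullback of connections, and satisfy (c). In particular, the symmetric monoidal category $\mathcal C'(R,T)$ is canonically independent of $T$.

No prime is inverted and no nilpotence is assumed. Since $\mathbb Z[\frac12][[t]]=\mathbb Z[\frac12][[h]]$, Theorem 3 contains the known case of the conjecture.

### Method

Our method is related to Holeman's description [H] of prismatic cohomology and prismatic envelopes as free constructions in derived $\delta$-rings. Witt vectors are right adjoint to the functor forgetting $\delta$. So plain ring maps out of the prismatic cohomology of $\mathbb A^1$ over a prism $(A,d)$ are points of $W/d$, and maps out of an envelope are solutions of a linear equation in Witt vectors. We use these Witt vector descriptions in three ways, proving directly what we need.

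* For Theorem 1, we attach a point of $W/(1+[q])$ to an *arbitrary* tensor equivalence.
* Since $-1=[q]$ in $W/(1+[q])$, the symmetry $x\mapsto-x$ should multiply $x^2$ by $q$. For Theorem 2, we show that every natural system behaves this way to first order.
* For Theorem 3, we solve the linear equation and show that the Witt components of the solution tend to zero.

The link between such Witt vectors and non-nilpotent connections comes from the sheared prismatization of Drinfeld and Bhatt–Kanaev–Mathew–Vologodsky–Zhang (see [BMV, Remark 1.21]). I have not seen the latter work, which may overlap with the $p$-adic part of §5. Patching over primes appears in [C].

## 2. Preliminaries

We use $p$-typical Witt vectors, with operators $F,V$, Teichmüller lifts $[b]$, and ghost components $\mathrm{gh}_i(z)=\sum_{j\le i}p^jz_j^{p^{i-j}}$.

Let $B$ be $p$-torsion-free with a Frobenius lift $\varphi$. There is a ring map $B\to W(B)$, $b\mapsto\underline b$, with $\mathrm{gh}_i(\underline b)=\varphi^i(b)$. Every Witt vector over $B$ is uniquely a sum $\sum_nV^n\underline{b_n}$, and
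$$\underline d\cdot V^n\underline b=V^n\underline{\varphi^n(d)b}.\tag{1}$$

**Lemma 2.1.** The $i$-th component $z_i$ of $[\epsilon^p]/p\in W(\mathbb Q[\epsilon])$ is a $\mathbb Z_{(p)}$-unit times $\epsilon^{p^{i+1}}/(p^{i+1})!$. Hence, if $n=\sum a_kp^k$ in base $p$, then $\epsilon^{a_0}\prod_{k\ge1}z_{k-1}^{a_k}$ is a $\mathbb Z_{(p)}$-unit times $\epsilon^n/n!$.

*Proof.* We have $z_i=\nu_i\epsilon^{p^{i+1}}$, where $\sum_{j\le i}p^j\nu_j^{p^{i-j}}=1/p$. We claim that $v_p(\nu_i)=-(1+p+\dots+p^i)$. This is clear for $i=0$. Inductively, among the terms with $j<i$, the term $j=i-1$ has strictly smallest valuation, namely $i-(1+\dots+p^i)<-1$. The term $p^i\nu_i$ must have the same valuation. Legendre's formula finishes the proof. ∎

In relative dimension one, let $\mathcal A(R,T)$ be the abelian category of finitely generated $R[[h]]$-modules with $q$-connection.

**Lemma 2.2.** In relative dimension one, a $\Lambda$-linear functor satisfying (a) is exact. It extends, uniquely up to isomorphism, to a right exact functor between the categories $\mathcal A$, and the extension satisfies (a).

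*Proof.* A three-term complex of finite projective modules is short exact if it is so modulo $h$. This gives exactness.

Let $D$ be the skew polynomial ring over $R[[h]]$ in $\nabla$. By noetherianity, each element of an object of $\mathcal A$ is killed by a monic $P\in D$, and $D/DP\in\mathcal C$. So every object of $\mathcal A$ is a quotient of an object of $\mathcal C$. Also $\mathcal C$ is closed under extensions and kernels of surjections. An exact functor on $\mathcal C$ therefore has a left derived functor, computed by resolutions in $\mathcal C$, and its $H_0$ is the required extension. Uniqueness and (a) follow by taking presentations. ∎

By uniqueness, extension respects composition and takes equivalences to equivalences. Notation introduced below is local to each section.

## 3. Proof of Theorem 1

Suppose $\Phi$ exists. Put $p=2$, $T=x+1$, $\mathcal O=\mathbb Z[x][[h]]$ and $d=1+q$. Let $y$ be another variable, and put $\epsilon=y-x$.

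### Step 1. Transporting the q-divided power algebra

In $\mathbb Q[x][[h]][y]$ consider, as in [P], the elements
$$e_n=\frac{(y-x)(y-qx)\cdots(y-q^{n-1}x)}{[n]_q!}.$$
They satisfy $\nabla_ye_n=e_{n-1}$ and $\nabla_xe_n=-\gamma_xe_{n-1}$. The first identity gives the $q$-Taylor formula
$$P=\sum_n(\nabla_y^nP)|_{y=x}\,e_n.\tag{2}$$
Thus $E=\bigoplus_n\mathcal Oe_n$ consists of those $P$ such that $(DP)|_{y=x}\in\mathcal O$ for every operator $D$ in the $\Lambda$-algebra generated by $y$ and $\nabla_y$. By the Leibniz rule, $E$ is a ring containing $y$.

With $\nabla_x$, the ring $E$ is a union of objects $E_{\le n}$ of $\mathcal C(\mathbb Z[x],x)$. Its multiplication and the operators $y,\gamma_y,\nabla_y$ are morphisms of ind-objects.

Hence $E'=\varinjlim\Phi(E_{\le n})$ is a commutative $\mathcal O[y]$-algebra, free over $\mathcal O$, with commuting operators $\nabla_T,\nabla_y$ satisfying the twisted Leibniz rules. By exactness, $\nabla_y$ is surjective on $E'$ with kernel $\mathcal O$.

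After possibly changing its sign, the isomorphism $E'/h\cong E/h$ preserves $1$. It is $\mathbb Z[x,y]$-linear, and both sides are torsion-free with rationalization $\mathbb Q[x,y]$. So it is a ring isomorphism
$$E'/h\cong\bigoplus_n\mathbb Z[x]\,\epsilon^n/n!.$$
In particular $E'$ is a domain, and $(E'/h^2)\otimes\mathbb Q=\mathbb Q[x,y,h]/h^2$. Setting $y=x$ defines a ring map
$$\mathrm{ev}:E'\to\mathbb Q[x,h]/h^2.$$

### Step 2. A point of W/d

The map $\gamma_y-1:E'\to hyE'$ is surjective. By successive approximation in the $V$-filtration, so is $\gamma_y-1:W(E')\to W(hyE')$. Choose $Z\in W(E')$ with $(\gamma_y-1)Z=([q]-1)[y^2]$. Then
$$\xi=[y^2]-(1+[q])Z\tag{3}$$
is $\gamma_y$-invariant, so $\xi\in W(\mathcal O)$. The vector $(\gamma_T-1)Z$ is also $\gamma_y$-invariant. Hence $(\gamma_T-1)\xi\in(1+[q])W(\mathcal O)$.

Give $\mathcal O$ the Frobenius lift $T\mapsto T^2$, $q\mapsto q^2$. It commutes with $\gamma_T$, and $\underline d=1+[q]$. Write $\xi=\sum V^n\underline{b_n}$. By (1),
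$$(\gamma_T-1)b_n\in(1+q^{2^n})\mathcal O.$$
The ring $\Lambda/(1+q^{2^n})=\mathbb Z_2[\zeta_{2^{n+1}}]$ is a domain, in which $q^k=1$ only if $2^{n+1}\mid k$. Therefore
$$b_n\in\mathbb Z[T^{2^{n+1}}][[h]]+(1+q^{2^n})\mathcal O.$$
By (1), we can change $Z$ by an element of $W(\mathcal O)$ so that $b_n\in\mathbb Z[T^{2^{n+1}}][[h]]$ for all $n$.

Now $\mathrm{gh}_i(\xi)=\sum_{n\le i}2^n\varphi^{i-n}(b_n)$, and $\varphi^j(h)\equiv2^jh\pmod{h^2}$. Thus
$$\mathrm{gh}_i(\xi)\equiv\alpha_i+2^ih\beta_i\pmod{h^2},\qquad\alpha_i,\beta_i\in\mathbb Z[T^{2^{i+1}}].\tag{4}$$

### Step 3. The denominators of ev

Let $u\in W(\mathbb Z[x])$ be the reduction of $\mathrm{ev}(Z)$ modulo $h$. By (3) and (4),
$$\mathrm{gh}_i(u)=\tfrac12(x^{2^{i+1}}-\alpha_i),\qquad \mathrm{gh}_i(\mathrm{ev}(Z)-u)=-2^{i-1}hc_i,$$
where $c_i=\mathrm{gh}_i(u)+\beta_i\in\mathbb Z[x]$. Since $(T-1)^{2^{i+1}}\equiv T^{2^{i+1}}+2T^{2^i}+1\pmod4$, there are $g_{i+1}\in\mathbb F_2[x]$ with
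$$c_i\equiv(x+g_{i+1}^2)^{2^i}\pmod 2.\tag{5}$$

Write $[y]-[x]-[\epsilon]=Vw$ with $w\in W(\mathbb Z[x,y])$, and put $z=Z-u-w$. We have $\mathrm{ev}(w)=0$ and $2w=[y^2]-[x^2]-[\epsilon^2]$. Therefore
$$2z\equiv[\epsilon^2]\pmod h,\qquad\mathrm{ev}(z_i)=-\tfrac h2c_i.$$
By Lemma 2.1, the squarefree monomials in $\epsilon,z_0,z_1,\dots$ form a basis of $(E'/h^2)\otimes\mathbb Z_{(2)}$. The map $\mathrm{ev}$ kills all of them except $1$ and the $z_i$.

Let hats denote completion at $\mathfrak n=(2,h,x)$. Then $\mathrm{ev}$ extends continuously to $\widehat E'\to\mathbb Z_2[[x]]\oplus\frac h2\mathbb Z_2[[x]]$. If $P\in\widehat E'$ reduces modulo $h$ to $\sum P_n\epsilon^n/n!$, then
$$\mathrm{ev}(P)=P_0+\tfrac h2H,\qquad H\equiv\sum_ic_iP_{2^{i+1}}\pmod2.\tag{6}$$

### Step 4. Testing on rank one objects

Let $f\in\mathbb Z[x]$ satisfy $f^2+f'\equiv s^2\pmod 2$ with $s\in x\mathbb F_2[x]$. We claim that
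$$\sum_ic_is^{2^{i+1}}\in\mathbb F_2[[x]]\quad\text{is a polynomial.}\tag{7}$$

Let $\lambda\in\mathbb Q[[x,h]]$ solve $\nabla_x\lambda=f\lambda$ with $\lambda(0)=1$. Write $\nabla_x^n\lambda=f_n\lambda$, so that $f_n=(\nabla_x+f\gamma_x)^n(1)\in\mathcal O$. Modulo $(2,h)$, the square of $\nabla_x+f\gamma_x$ is multiplication by $s^2$. Hence $f_n\to0$ $\mathfrak n$-adically, and $f_{2^{i+1}}\equiv s^{2^{i+1}}\pmod{(2,h)}$.

By (2),
$$P^0:=\lambda(y)/\lambda(x)=\sum f_ne_n\in\widehat E\subset\mathbb Q_2[[x,y,h]].$$
This element satisfies $\nabla_yP^0=f(y)P^0$ and $\nabla_xP^0=-f(1+hxf)^{-1}P^0$. So there is a rank one object $N$ with compatible morphisms $N/I\to E/I$, $1\mapsto P^0$, killed by $\nabla_y-f(y)$. Here $I$ runs over the $\nabla_x$-stable $\mathfrak n$-adically open ideals of $\mathcal O$.

Apply $\Phi$, extended by Lemma 2.2. We have $\Phi(\mathcal O/I)=\mathcal O/I'$, where $I'$ contains a power of $h$ and $I'+(h)=I+(h)$. Applying the same to $\Phi^{-1}$ shows that $I\mapsto I'$ is a bijection onto the $\nabla_T$-stable open ideals. Both families are cofinal, because they contain the ideals $((2,h)^m,x^{2^m})$. By monoidality and right exactness, $\Phi(M/I)=\Phi(M)/I'$.

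The module $\Phi(N)$ is free of rank one. Passing to the limit, we obtain $P\in\widehat E'$ and $g\in\mathcal O$ with
$$P\equiv P^0\pmod h,\qquad\nabla_yP=f(y)P,\qquad\nabla_TP=gP.$$

On $\mathbb Q[x,y,h]/h^2$, the operator
$$\Delta=2\nabla_y-hy\nabla_y^2+2\nabla_T-hT\nabla_T^2$$
equals $2(\partial_x+\partial_y)$. Thus $\mathrm{ev}\circ\Delta=2\partial_x\circ\mathrm{ev}$, and by continuity this holds on $\widehat E'$.

Modulo $h^2$, the element $\Delta P$ is a *polynomial* multiple of $P$. So the logarithmic derivative of $\mathrm{ev}(P)=1+\frac h2H$ is a polynomial. Since $\mathbb Z_2$ has characteristic zero, $H$ is a polynomial. Now (6) gives (7).

### Step 5. The contradiction

Put $g_0=0$ and $C_i(s)=\sum_{j\ge0}(xs^2+g_{i+j}s)^{2^j}\in\mathbb F_2[[x]]$. Then
$$C_i(s)=xs^2+g_is+C_{i+1}(s)^2.\tag{8}$$
By (5) and (7), $C_0(s)$ is a polynomial, and hence so is every $C_i(s)$. This applies to $s=x^m$ for even $m\ge2$ (take $f=x^m$), and to $s=x^3+x$ (take $f=x^3$).

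Let $s_1=x^2$, $s_2=x^3+x$ and $D_i=\max(7,\deg C_i(s_1),\deg C_i(s_2))$. Differentiating (8) gives
$$x^2g_i'=C_i(s_1)'+s_1^2,\qquad(x+1)^2(xg_i)'=C_i(s_2)'+s_2^2.$$
Since $g_i=(xg_i)'+xg_i'$, we get $\deg g_i\le D_i-2$. Then (8) gives $2\deg C_{i+1}(s_k)\le D_i+1$, so $D_{i+1}\le D_i$. Thus $\deg g_i\le D_0$ for all $i$.

Take $s=x^m$ with $m>D_0$ even. By (8), every $C_i(s)$ contains the monomial $x^{2m+1}$. Using (8) again, $\deg C_i(s)=2\deg C_{i+1}(s)>0$ for all $i$. This is impossible. ∎

## 4. Proof of Theorem 2

Suppose a natural system exists. We determine the action of $x\mapsto-x$ modulo $h^2$ near the origin, and show that it does not preserve polynomial $q$-connections.

### Step 1. From functors to automorphisms

Let $k$ be a perfect field of characteristic 2, and put $W=W(k)$. In $W[[h]]\langle x,\nabla\rangle/(\nabla x-qx\nabla-1)$, the elements $x^{2^n}$ and $\nabla^{2^n}$ are central modulo $(2,h)^n$. Completing along the ideals $((2,h)^n,x^{2^n},\nabla^{2^n})$ gives
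$$\mathbb D_k=\Big\{\sum_{i,j\ge0}c_{ij}x^i\nabla^j:\ c_{ij}\in W[[h]]\Big\}.$$
Its radical is $(2,h,x^2,\nabla^2)$, with quotient $M_2(k)$, and the powers of the radical define its topology. The centre of $\mathbb D_k/h$ is $W$, and the centre of $\mathbb D_k$ is $W[[h]]$. Give $x^i\nabla^j$ *weight* $i-j$.

Let $\mathcal G$ be the group of $W[[h]]$-algebra automorphisms that are the identity modulo $h$. Let $\mathcal I=\mathrm{Ad}(1+h\mathbb D_k)$. If $k$ is finite, these are pro-2 groups.

For odd $\ell$, choose a localization $A_\ell$ of $\mathbb Z[\zeta_\ell,1/\ell]$ at one element such that $k_\ell=A_\ell/2$ is a field. Take $A_1=\mathbb Z$. Consider the rings $R=A_\ell[x,1/r]$ with $r(0)=1$, framed by $x$. The objects of $\mathcal A(R,x)$ on which $2,h,x,\nabla$ act nilpotently form the category $\mathcal F$ of finite discrete $\mathbb D_{k_\ell}$-modules. It does not depend on $r$.

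Let $\Gamma_\ell$ be the group of substitutions
$$x\mapsto\frac{\lambda x}{1+ux},\qquad\lambda\in A_\ell^\times,\ u\in A_\ell.$$
Each $g\in\Gamma_\ell$ gives étale maps between such rings. The functor $g^\dagger$ preserves $\mathcal F$. Indeed, by right exactness it suffices to check this on objects killed by $(2,h)$, where it follows from (a) and the compatibility of $p$-curvature with pullback. By (b) and (c), we obtain autoequivalences of $\mathcal F$, independent of $r$ and multiplicative in $g$ up to isomorphism.

Such an equivalence is tensor product with the bimodule $\mathcal P$ obtained by applying it to the pro-object $\mathbb D=\mathbb D_{k_\ell}$. This is a projective profinite left module. By (a), $\mathcal P/h$ is $\mathbb D/h$ with right action twisted by $g$. Lifting the generator gives a split surjection $\mathbb D\to\mathcal P$, which is an isomorphism by Nakayama's lemma.

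The right action is therefore given by an automorphism $\alpha_g$ of $\mathbb D$ that reduces to $g$ modulo $h$. It is $\Lambda$-linear, and it is $W$-linear because $W$ is étale over $\mathbb Z_2$. Moreover,
$$\alpha_g\alpha_{g'}\in\mathcal I\,\alpha_{gg'}.$$
Here the conjugating unit is central modulo $h$, so it can be scaled into $1+h\mathbb D$.

Let $s$ denote the substitution $x\mapsto-x$, and also the automorphism $(x,\nabla)\mapsto(-x,-\nabla)$. Let $S=\alpha_s$ for $\ell=1$. By (b) and (c), applied to $\mathbb Z[x]\to A_\ell[x]$, we may take $\alpha_s$ to be the scalar extension of $S$ **for every $\ell$**.

### Step 2. The action at q = −1

The algebra $\mathbb D/(q+1)$ is Azumaya over its centre $W[[a,b]]$, where $a=x^2$ and $b=\nabla^2$. We claim that
$$\text{the coefficient of }a\text{ in }S(a)\in W[[a,b]]\text{ is }-1\bmod4.\tag{9}$$

Take $\ell=7$, so that $k=\mathbb F_8$. The $\alpha_g$ define an action of $\Gamma_7$ on $W[[a,b]]$. Modulo 2, this action preserves the ideal $(b)$ and sends $a$ to $\lambda^2a/(1+u^2a)$. It follows that $\rho(g)(a)=\alpha_g(a)|_{b=0}$ defines an action on $(W/4)[[a]]$.

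Another action with the same reduction modulo 2 is
$$\rho_0(g)(a)=\frac{\varphi(\lambda)a}{1+\varphi(u)a},$$
where $\varphi$ is the Frobenius of $W$. Write $\rho(g)=(1+2c(g))\rho_0(g)$. Then $c$ is a 1-cocycle with values in $k[[a]]\partial_a$.

Subtract a coboundary so that $c$ vanishes on the scalings $\mu_7$. This does not change $c(s)$, since $s$ acts trivially modulo 2. As $s$ commutes with $\mu_7$, the vector field $c(s)$ is $\mu_7$-invariant, so its constant coefficient is zero.

Let $T_u(x)=x/(1+ux)$, and write $c(T_u)=(f_0(u)+f_1(u)a+\cdots)\partial_a$. The $T_u$ act trivially on vector fields modulo $a^2$. So $f_0$ and $f_1$ are additive, and factor through $A_7/2=\mathbb F_8$. Conjugation by $\zeta\in\mu_7$ gives $f_j(\zeta u)=\zeta^{2j-2}f_j(u)$. Thus $f_0,f_1$ are multiples of $u^5,u^7$ respectively. Additive functions on $\mathbb F_8$ are combinations of $u,u^2,u^4$, so $f_0=f_1=0$.

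Since $(sT_1)^2=1$, the vector field $c(s)+c(T_1)=f\partial_a$ is $T_1$-invariant. This means that
$$f(a)(1+a)^{-2}=f\big(a/(1+a)\big).$$
Comparing coefficients of $a^2$ shows that the constant and linear coefficients of $f$ agree. So the linear coefficient of $c(s)$ is zero. As $\rho_0(s)(a)=-a$, this proves (9).

### Step 3. Making S preserve weights

Let $m$ be the automorphism $(x,\nabla)\mapsto(\zeta_\ell x,\zeta_\ell^{-1}\nabla)$, and let $M\in\mathcal Gm$ be the automorphism attached to $x\mapsto\zeta_\ell x$. The profinite Schur–Zassenhaus theorem has three consequences.

1. We can change $M$ by an element of $\mathcal I$ so that $M^\ell=1$.
2. Since $SMS^{-1}\in\mathcal IM$, there is $\iota_\ell\in\mathcal I$ such that $\iota_\ell S$ commutes with $M$.
3. There is $\beta_\ell\in\mathcal G$ with $\beta_\ell M\beta_\ell^{-1}=m$.

So $S_\ell=\beta_\ell\iota_\ell S\beta_\ell^{-1}$ commutes with $m$; that is, it preserves weights modulo $\ell$. Write $S_\ell^2=\mathrm{Ad}(U_\ell)$ with $U_\ell\equiv1\pmod h$. Then $m(U_\ell)U_\ell^{-1}$ is central, congruent to 1 modulo $h$, and of order dividing $\ell$. It therefore equals 1, and all weights of $U_\ell$ are divisible by $\ell$.

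Let $k$ be a nonprincipal ultraproduct of the $k_\ell$. The map $\prod W(k_\ell)=W(\prod k_\ell)\to W(k)$, applied to coefficients, gives a ring map $\prod\mathbb D_{k_\ell}\to\mathbb D_k$. Apply it to the $U_\ell$, to the units defining the $\iota_\ell$, and to $\beta_\ell(x),\beta_\ell(\nabla)$. We obtain $\beta\in\mathcal G$, $\iota\in\mathcal I$ and $U\in1+h\mathbb D_k$ such that
$$S':=\beta\iota S\beta^{-1}\quad\text{satisfies}\quad S'^2=\mathrm{Ad}(U).$$
A nonzero integer is divisible by only finitely many $\ell$. Hence $S'$ preserves weights and $U$ has weight zero. From now on we work over this $k$.

### Step 4. Computing S modulo h²

Put $Y=x\nabla$ and $\gamma=1+hY$. Since $x^n\nabla^n=q^{-\binom n2}\prod_{j<n}(Y-[j]_q)$, the weight zero subring is
$$\mathbb D^0=W[[h,Y]]\times W[[h,Y-1]].$$
Let $e=(0,1)$. For $P\in\mathbb D^0$ we have $Px=x\sigma(P)$, where $\sigma(Y)=1+qY$. Thus $\sigma(\gamma)=q\gamma$ and $\sigma(e)=1-e$.

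We use the following fact twice. Over a complete noetherian local domain, a power series in one variable that vanishes at infinitely many points of the maximal ideal is zero.

Write $S'(x)=-xF$ with $F\in1+h\mathbb D^0$, and put $Y'=S'(Y)$. Applying $S'$ to $Yx=x(1+qY)$ gives $\sigma(Y')=1+qY'$. Also $Y'\in x\mathbb D^0\nabla$ vanishes at $Y=0$. So $Y'([j]_q)=[j]_q$ for all $j\ge0$, and therefore $Y'=Y$. Evaluating $S'^2=\mathrm{Ad}(U)$ on $x$ now gives
$$\sigma(U)/U=F^2.\tag{10}$$

Pass to the first factor of $\mathbb D^0$ modulo 2, which is $k[[h,Y]]$. Put $\tau=\sigma^2$. By (10), $\tau(U)/U$ is a square. The derivations
$$\gamma\partial_Y\qquad\text{and}\qquad h\partial_h-Y\partial_Y$$
commute with $\tau$. It suffices to check this on $h$ and $\gamma$, using $\tau(\gamma)=q^2\gamma$ and characteristic 2.

Both logarithmic derivatives of $U$ are therefore $\tau$-invariant. An invariant series takes the same value at all the points $Y=[2j]_q$, so it lies in $k[[h]]$. Writing $U\equiv1+hU_1\pmod{h^2}$, we find that $\partial_YU_1$ and $U_1-Y\partial_YU_1$ are constant modulo 2 on the first factor.

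By (10), $U_1$ is $\sigma$-invariant modulo 2. Hence, on both factors,
$$U_1=c+\kappa(Y-e)+2G\qquad\text{for some }c,\kappa\in W,\ G\in\mathbb D^0/h.$$
Here $\kappa$ may be any lift of its class modulo 2. Now (10) gives $F\equiv1+h(\kappa e+\sigma G-G)$. After composing $S'$ with an element of $\mathcal I$, we have
$$S'(x)\equiv-x(1+\kappa he),\qquad S'(x^2)\equiv(1+\kappa h)x^2\pmod{h^2}.$$

At $h=-2$, the automorphisms $S$ and $\beta$ are the identity on the centre modulo 2, so they commute on the centre modulo 4. Thus $S$ and $S'$ agree there. By (9), $1-2\kappa\equiv-1\pmod4$, so we may take $\kappa=1$. Therefore
$$S'\equiv s\circ(1+h\theta)\pmod{h^2},\tag{11}$$
where $\theta$ is a derivation of $\mathbb D_k/h$ with $\theta(x)=xe$ and $\theta(Y)=0$.

Formula (11) also holds for $S$, up to $\mathcal I$. To see this, write $\beta\equiv1+hw$. Then $\beta S\beta^{-1}S^{-1}\equiv1+h(w-sws)$, and $w-sws$ is a convergent sum of derivations $w_n$ of odd weights $n$. In $\mathbb D_k/h$ we have $[Y,P]=\mathrm{wt}(P)P$ for homogeneous $P$. Applying $w_n$ gives $w_n=-\mathrm{ad}(w_n(Y))/n$. Since $n$ is a unit in $W$, the derivation $w-sws$ is inner.

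### Step 5. The contradiction

Let $L=\mathbb Z[x][[h]]\cdot\mathbf 1$ with $\nabla\mathbf 1=x^2\mathbf 1$. Modulo $(2,h)$, the operator $\nabla^2$ is multiplication by $x^4$. So the inverse limit of the quotients of $L$ lying in $\mathcal F$ is its $(2,h,x)$-adic completion $\widehat L$. The same holds for $s^\dagger L$, which is free of rank one by (a).

The equivalence $s^\dagger$ and its inverse preserve $\mathcal F$. So the completion of $s^\dagger L$ is $\widehat L$ with its action twisted by $S^{-1}$.

Extend scalars to $W$ and use (11). Twisting by $s$ preserves polynomial $q$-connections. Hence $\widehat L/h^2$, with its action twisted by $1-h\theta$, is the completion of a $q$-connection
$$\nabla\mathbf 1=(x^2+h\pi)\mathbf 1,\qquad\pi\in\mathbb Z[x].$$
On the other hand, on the original generator the twisted action is $\nabla\mathbf 1=(x^2+h\eta)\mathbf 1$, where $\eta\mathbf 1=-\theta(\nabla-x^2)\mathbf 1$. An isomorphism between the two is multiplication by a constant times $1+hu$, with $u\in W[[x]]$. Therefore
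$$\eta\in\mathbb Z[x]+\partial_xW[[x]].\tag{12}$$

We compute $\eta$. Apply $\theta$ to $x(\nabla-x^2)=Y-x^3$, and let the result act on $\mathbf 1$. This gives
$$x\eta\mathbf 1=\theta(x^3)\mathbf 1=x^3(1+e)\mathbf 1.$$
Modulo $h$ we have $e=\lim Y^{2^n}$. After inverting 2, the elements $x^j\exp(-x^3/3)\mathbf 1$ are eigenvectors of $Y$ with eigenvalues $j$. So, modulo any power of $x$, the idempotent $e$ projects onto the odd $j$. It follows that
$$e\mathbf 1=\tfrac12\big(1-\exp(-2x^3/3)\big)\mathbf 1,\qquad \eta=\partial_x\Big(\tfrac12x^3+\tfrac14\exp(-2x^3/3)\Big).$$
For every $i\ge1$, the coefficient of $x^{3\cdot2^i}$ in this primitive has 2-adic valuation
$$-2+2^i-v_2\big((2^i)!\big)=-1.$$
But (12) allows only finitely many non-integral coefficients. ∎

## 5. Proof of Theorem 3

Over a $\mathbb Q$-algebra, the formula $\gamma_i=\exp(\log q\cdot T_i\partial_i)$ identifies flat $q$-connections with flat connections, compatibly with tensor products. It expresses each of $\nabla_i,\partial_i$ as a $t$-adically convergent series in $T_i$ and the other, with no division by $T_i$.

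Let $f:R\to R'$ be a ring map, and call the framings $T$ and $S$. For $M\in\mathcal C'(R,T)$, pullback of connections equips
$$\mathcal V=(R'\otimes\mathbb Q)[[t]]\otimes_{R[[t]]}M$$
with a flat $q$-connection for $S$. This rational construction is a symmetric monoidal pseudofunctor. We define $f^\dagger M$ as a lattice in $\mathcal V$, working first at a fixed prime $p$.

### Step 1. The envelope

Let $R'_p$ be the $p$-adic completion of $R'$. Put $\epsilon_i=T_i-f(T_i)\in R'\otimes R$, and
$$A=R'_p[[t]],\qquad B=A[[\epsilon]],\qquad Q=R'_p[1/p][[\epsilon,t]],\qquad\mathfrak a=(\epsilon,t)\subset Q.$$
By étaleness, $B$ is the completion of $(R'\otimes R)[t]$ along $p$, $t$ and the graph of $f$. It has a Frobenius lift $\varphi$ raising $v,T_i,S_j$ to their $p$-th powers, which commutes with all $\gamma_{T_i}$ and $\gamma_{S_j}$.

Topologize $Q$ as the inverse limit of the $p$-adic Banach spaces $Q/\mathfrak a^n$. The operators $\nabla_{T_i},\nabla_{S_j}$ act continuously on $Q$.

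We use the symmetric quantum integer
$$d=v^{1-p}[p]_q=v^{1-p}+v^{3-p}+\dots+v^{p-1}.$$
Its exponents sum to zero. Expanding $v^{jp^k}=\exp(jp^k\log v)$ therefore gives, for each fixed $n$,
$$\varphi^k(d)=p+O(p^{2k})\quad\text{in }\mathbb Q_p[t]/t^n.\tag{13}$$
For $p=2$, this is where the square root is needed.

Write $\underline{\epsilon_i}=[\epsilon_i]+Vw_i$ in $W(B)$. In analogy with Holeman's description of envelopes, let $E$ be the $B$-algebra representing Witt vector solutions $y_i$ of
$$\underline d\,y_i=F\underline{\epsilon_i}.$$
In terms of $z_i=y_i-w_i$, these equations read
$$\underline d\,z_i=[\epsilon_i^p]+(p-\underline d)w_i.\tag{14}$$
They have a unique solution over $Q$, since $\underline d$ is a unit in $W(Q)$. Let $P^0\subset Q$ be the image of $E$, and let $P=P_f$ be its closure.

For a multi-index $\alpha$, write $\alpha_i=\sum_ka_{ik}p^k$ in base $p$ and put
$$e_\alpha=\prod_i\epsilon_i^{a_{i0}}\prod_{k\ge1}z_{i,k-1}^{a_{ik}}.$$
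Modulo $t$, equation (14) says $z_i=[\epsilon_i^p]/p$. So $z_{i,k}\in\mathfrak a$. By Lemma 2.1, $e_\alpha$ reduces to a $p$-adic unit times $\epsilon^\alpha/\alpha!$.

**Proposition 5.1.** The $e_\alpha$ tend to zero in $Q$, and $P=\prod_\alpha Ae_\alpha$. In particular, $P$ is $t$-adically complete, $P\cap tQ=tP$, and $P/t=\prod_\alpha R'_p\,\epsilon^\alpha/\alpha!$. The ring $P$ is stable under all $\nabla_{T_i}$ and $\nabla_{S_j}$.

*Proof.* Work in $Q/\mathfrak a^n$. The ghost components of $w_i$ are bounded, and $\epsilon_i^{p^{k+1}}=0$ for large $k$. So (13) and (14) give $p^{-k}\mathrm{gh}_k(z_i)\to0$. For large $k$,
$$z_{i,k}=p^{-k}\mathrm{gh}_k(z_i)-\sum_{j\ge1,\ p^j<n}p^{-j}z_{i,k-j}^{p^j}.$$
The last sum depends only on the components of $z_i$ modulo $\mathfrak a^{n-1}$. By induction on $n$, we get $z_{i,k}\to0$ as $k\to\infty$.

Only products of fewer than $n$ of the elements $\epsilon_i,z_{i,k}$ survive modulo $\mathfrak a^n$. Hence $e_\alpha\to0$, and $P^0$ is bounded modulo each $\mathfrak a^n$.

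We thus have a continuous map $\prod_\alpha A\to Q$, $(c_\alpha)\mapsto\sum c_\alpha e_\alpha$. It is injective with closed image. Indeed, the constant terms of the $c_\alpha$ are recovered continuously by reducing the sum modulo $t$. One then subtracts their contribution, divides by $t$, and repeats.

Modulo $(p,t)$, equation (14) becomes
$$(0,z_{i,0}^p,z_{i,1}^p,\dots)=(\epsilon_i^p,0,0,\dots).$$
So the $e_\alpha$ span $E/(p,t)$ over $A$, and hence they span $E/(p,t)^m$ for every $m$. By boundedness, $P^0$ lies in the closure of their span. This proves $P=\prod Ae_\alpha$.

Finally, let $X$ be one of the $T_i,S_j$. Then $(\gamma_X-1)\epsilon_i=hXb$ for some $b\in B$, so
$$(\gamma_X-1)y_i=\underline{v^{p-1}hX^p\varphi(b)}\in W(hXB).$$
Thus $(\gamma_X-1)P^0\subset hXP^0$. Since $hX$ is a nonzerodivisor in $Q$, the operator $\nabla_X$ preserves $P^0$, and hence $P$. ∎

### Step 2. The p-adic lattice

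Consider the Koszul complex of the $\nabla_{T_i}$ on $P\otimes_{R[[t]]}M$. Modulo $t$, it is the de Rham complex with coefficients in the divided power *series* ring. Taylor's formula converges in that ring for every connection. By the divided power Poincaré lemma, the reduced complex is a resolution of $R'_p\otimes_RM/t$.

The terms of the complex are $t$-complete and $t$-torsion-free. Hence
$$N_p=(P\otimes M)^{\nabla_T=0}$$
is $t$-complete and $t$-torsion-free, with $N_p/t=R'_p\otimes_RM/t$. It is therefore finite projective over $A$. It is stable under the $\nabla_{S_j}$, and reduction modulo $t$ shows that
$$P\otimes_AN_p\xrightarrow{\ \sim\ }P\otimes_{R[[t]]}M.\tag{15}$$

Setting $\epsilon=0$ identifies $(Q\otimes M)^{\nabla_T=0}$ with $\mathcal V_p=R'_p[1/p][[t]]\otimes M$, carrying the pullback connection. The inverse is given by the Taylor isomorphism. We regard $N_p$ as a lattice in $\mathcal V_p$ in this way.

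We will use the following consequence of Nakayama's lemma: an inclusion between such lattices with the same reduction modulo $t$ is an equality.

*Tensor products.* Since $P$ is a ring, $N_p(M)\otimes N_p(M')\subset N_p(M\otimes M')$. So equality holds. Likewise the unit object is preserved.

*Compatible framings.* If $f(T)=S$, then the map $B\to A$, $\epsilon\mapsto0$, commutes with $\varphi$. So setting $\epsilon=0$ kills the $y_i$ and sends $P$ into $A$. Hence $N_p=A\otimes M$.

*Large primes.* If $p>n$, then $d$ is $p$ times a unit in the $\delta$-ring $\mathbb Z_p[t]/t^n$. At $\epsilon=0$ we have $\underline d\,y_i=pw_i$, so $y_i|_{\epsilon=0}$ is integral modulo $t^n$. Therefore
$$N_p/t^n=(A\otimes M)/t^n\qquad(p>n).\tag{16}$$

### Step 3. Patching

Let $N^{(n)}\subset\mathcal V/t^n$ consist of the elements whose image lies in $N_p/t^n$ for every $p$. Put $L=(R'[[t]]\otimes M)/t^n$, and let $L_p$ be its $p$-adic completion. By (16), there is an integer $m\ge1$ such that
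$$mL_p\subset N_p/t^n\subset m^{-1}L_p\qquad\text{for all }p.$$
Decompose $m^{-1}L/mL$ into its $p$-primary parts. This shows that $N^{(n)}$ is finitely generated, with $p$-adic completion $N_p/t^n$ and rationalization $\mathcal V/t^n$.

The sequences
$$0\to N^{(1)}\xrightarrow{t^n}N^{(n+1)}\to N^{(n)}\to0$$
are exact, since they are exact rationally and after every $p$-completion. So
$$f^\dagger M:=\varprojlim_nN^{(n)}\subset\mathcal V$$
is $t$-complete and $t$-torsion-free, with reduction $N^{(1)}=f^*(M/t)$. It is therefore finite projective over $R'[[t]]$.

This module is stable under the $\nabla_{S_j}$, is functorial in $M$, and satisfies $A\otimes f^\dagger M=N_p$. By Step 2, $f^\dagger$ is symmetric monoidal and satisfies (c).

### Step 4. Composition

Let $g:R'\to R''$ be another map. We show that $g^\dagger f^\dagger M$ and $(gf)^\dagger M$ are the same lattice in the rational pullback. It suffices to do so at each $p$.

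Put $\epsilon'_j=S_j-g(S_j)$, and form the completed triple products
$$\widetilde B=R''_p[[\epsilon',\epsilon,t]]\subset\widetilde Q=R''_p[1/p][[\epsilon',\epsilon,t]].$$
They receive maps from the rings $B$ and $Q$ attached to $f$, $g$ and $gf$. The maps on the rings $B$ commute with Frobenius.

Let $\widetilde P$ be the closed subring generated by the images of $P_f$ and $P_g$. Let $e'_\beta$ be the basis of $P_g$. The coefficient ring $R'_p[[t]]$ of $P_f$ maps into $P_g$. So, as in Proposition 5.1,
$$\widetilde P=\prod_{\alpha,\beta}R''_p[[t]]\,e'_\beta e_\alpha.$$
Reducing successively modulo $t$ gives
$$\widetilde P\cap R''_p[1/p][[t]]=R''_p[[t]].\tag{17}$$

Each $T_i-gf(T_i)$ lies in $(\epsilon,\epsilon')\widetilde B$. Because the equations defining the envelopes are linear, the Witt vectors $y_i$ for $gf$ are $W(\widetilde B)$-linear combinations of those for $f$ and $g$. Thus $P_{gf}$ maps into $\widetilde P$.

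Now (15) and the cocycle identity for Taylor isomorphisms give, inside $\widetilde Q\otimes M$,
$$\widetilde P\otimes g^\dagger f^\dagger M=\widetilde P\otimes f^\dagger M=\widetilde P\otimes M=\widetilde P\otimes(gf)^\dagger M.$$
By (17) and projectivity, the two $p$-adic lattices coincide.

All coherence identities are inherited from rational pullback, since the modules $f^\dagger M$ are submodules of the rational pullbacks. Taking $f=\mathrm{id}_R$ with two framings gives the canonical equivalences. ∎

## References

[BMV] B. Bhatt, A. Mathew, V. Vologodsky, *Sheared Witt vectors*, arXiv:2607.01178.

[BS] B. Bhatt, P. Scholze, *Prisms and prismatic cohomology*, Ann. of Math. 196 (2022), 1135–1275.

[C] A. Chatzistamatiou, *q-crystals and q-connections*, arXiv:2010.02504.

[GLQ] M. Gros, B. Le Stum, A. Quirós, *Cartier transform and prismatic crystals*, arXiv:2203.09897.

[H] A. Holeman, *Derived δ-rings and relative prismatic cohomology*, arXiv preprint, March 2023.

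[MT] M. Morrow, T. Tsuji, *Generalised representations as q-connections in integral p-adic Hodge theory*, arXiv:2010.04059.

[P] J. P. Pridham, *On q-de Rham cohomology via Λ-rings*, arXiv:1608.07142.

[S] P. Scholze, *Canonical q-deformations in arithmetic geometry*, Ann. Fac. Sci. Toulouse Math. (6) 26 (2017), 1163–1192.
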